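\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{\large\textsc{Approximate linearization of conservative torus homeomorphisms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every orientation- and area-preserving homeomorphism of the two-torus without periodic points is a uniform limit of smooth conjugates of affine maps. Neither regularity nor bounded deviations are assumed. If the map has a unique irrational rotation number $\alpha$ in some rational direction, all approximating maps can be chosen to have the circle rotation $R_\alpha$ as a factor. On the closed annulus, we show that every area-preserving irrational pseudo-rotation lies in the closure of the conjugacy class of its own rotation.
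\end{abstract}

\section{Introduction}

How closely must a dynamical system without periodic points resemble a rigid rotation? On the circle there are two classical answers. An orientation-preserving homeomorphism with irrational rotation number $\alpha$ is semiconjugate to the rotation $R_\alpha$, and it is a uniform limit of conjugates of $R_\alpha$. Neither statement needs smoothness or an arithmetic condition.

On the two-torus, the first statement holds only under further hypotheses. J\"ager \cite{J} proved it for area-preserving totally irrational pseudo-rotations with bounded deviations. J\"ager and Tal \cite{JT} showed that, for area-preserving maps with no annular iterate, an irrational rotation factor exists precisely when the deviations from an irrational speed are bounded in a rational direction. For later developments, see \cite{K,CK}. The hypotheses cannot be dropped. There are weakly mixing minimal pseudo-rotations \cite{KK}, and there are annular ones with bounded deviations but no irrational rotation factor \cite{JT}. Even a minimal extension of a rotation may have positive entropy \cite{R}.

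We show that, in the conservative setting, the second statement survives all of these phenomena. The problem has two sources. Kwapisz \cite{Kw} on the torus, and B\'eguin, Crovisier, Le~Roux and Patou \cite{BCLP} on the closed annulus, showed how to conjugate an irrational pseudo-rotation arbitrarily close to its rotation. This left open whether the pseudo-rotation is in turn a limit of conjugates of the rotation, as in the constructions of Anosov and Katok \cite{AK}. The second source is Katok's question whether low-dimensional conservative systems of zero entropy are limits of integrable ones. In response to it, Bramham \cite{B} proved that a smooth area-preserving irrational pseudo-rotation of the disk is a uniform limit of conjugates of rational rotations, and Le~Calvez \cite{LC2} extended this to class $C^1$. To our knowledge, no such result was available on the torus, for homeomorphisms, or with the rotation number kept fixed.

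Denote by $x,y$ the coordinate functions and by $e_1,e_2$ the standard basis of $\R^2$. We say that a homeomorphism $f$ of $\T^2=\R^2/\Z^2$, or its lift $F$, is of {\em type} $k\in\Z$ if
\[
F(z+e_1)=F(z)+e_1+ke_2\quad\text{and}\quad F(z+e_2)=F(z)+e_2 .
\]
By the Lefschetz formula, every orientation-preserving homeomorphism without periodic points has this form after a linear change of coordinates. The {\em rotation interval} $\rho_1(F)$ consists of the limit points of all sequences $x(F^n(z_n)-z_n)/n$. The affine maps of type $k$ are
\[
A_{\alpha,\beta}(x,y)=(x+\alpha,\ y+kx+\beta).
\]

\begin{thm}\label{t.main}
Let $f$ be an orientation- and area-preserving homeomorphism of $\T^2$ without periodic points. Then there are affine maps $A_n$ and $C^\infty$-diffeomorphisms $h_n$ homotopic to the identity such that $h_nA_nh_n^{-1}\to f$ uniformly.

If $f$ is of type $k$ and $\rho_1(F)=\{\alpha\}$ with $\alpha\notin\Q$, one can take $A_n=A_{\alpha,\beta_n}$, with $\beta_n=0$ when $k\neq0$.
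\end{thm}

No distinction between the annular and the non-annular case is needed. In fact, the proof also settles the question of \cite{BCLP} for conservative maps. Recall that an {\em irrational pseudo-rotation} of the closed annulus is a homeomorphism isotopic to the identity all of whose orbits have the same irrational rotation number.

\begin{thm}\label{t.annulus}
Let $f$ be an area-preserving irrational pseudo-rotation of the closed annulus with rotation number $\alpha$. Then there are $C^\infty$-diffeomorphisms $h_n$ isotopic to the identity such that $h_n(R_\alpha\times\mathrm{Id})h_n^{-1}\to f$ uniformly.
\end{thm}

Together with \cite{BCLP}, this gives a classification in the spirit of Poincar\'e: two such maps have the same closure of their conjugacy classes, in the group of homeomorphisms isotopic to the identity, if and only if their rotation numbers agree. Blowing up the fixed point also recovers the approximation theorems of Bramham and Le~Calvez.

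Every minimal torus homeomorphism is conjugate to an area-preserving one \cite{OU}. Hence Theorem~\ref{t.main} has the following consequence.

\begin{cor}\label{c.minimal}
Every orientation-preserving minimal homeomorphism of $\T^2$ is a uniform limit of smooth conjugates of minimal affine maps. Among the minimal homeomorphisms homotopic to the identity, a generic one is uniquely ergodic, uniformly rigid and topologically weakly mixing. In particular, it has no irrational rotation factor.
\end{cor}

We point out two limitations. As in \cite{B,LC2}, the conjugacies are not claimed to preserve area. Further, for $k=0$ we keep only one component of the rotation vector fixed.

The idea of reading off an approximating map from a foliation by solutions of Floer's equation is due to Bramham \cite{B}, who builds on the work of Hofer, Wysocki and Zehnder \cite{HWZ}. A finite-dimensional counterpart, based on the monotonicity of winding numbers, was developed by Le~Calvez \cite{LC1,LC2}. In these works the solutions are periodic in the time variable. We instead make them periodic in the other variable, so that they describe essential closed curves drifting across the torus (compare \cite{Mo}). Such solutions exist and are unique for {\em every} diffeomorphism of type $k$, and they define a skew product over a circle homeomorphism. An argument with returning disks, in the spirit of Franks \cite{F}, shows that the curves cannot sweep over a disk of definite size in unit time. Koebe's theorem turns this into an estimate which depends only on the modulus of continuity of $f$.

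Section~\ref{Prelim} contains the preliminaries and the construction of the skew products. Theorem~\ref{t.main} and Corollary~\ref{c.minimal} are proved in Section~\ref{Proof}, and Theorem~\ref{t.annulus} in Section~\ref{Annulus}.

\section{Definitions and preliminaries}\label{Prelim}

Throughout, we fix a Euclidean norm on $\R^2$ with area form $dx\wedge dy$. We identify $\R^2$ with $\C$ by letting $i$ act as the positive quarter turn for this norm, so that $\det(v,iv)=|v|^2$. The basis $e_1,e_2$ need not be orthonormal. This will allow us to change the basis of $\Z^2$ without changing distances. The group of homeomorphisms of $\R^2$ commuting with the integer translations is denoted by $\cH$.

\subsection{Rotation intervals and returning disks.}

Let $F$ be of type $k$. The interval $\rho_1(F)$ is the set of integrals of the periodic function $x\circ F-x$ with respect to the $f$-invariant probability measures \cite{MZ}. We have $b<\min\rho_1(F)$ if and only if there is $N\ge1$ with
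\begin{equation}\label{e.N}
x(F^N(z))-x(z)>Nb\quad\text{for all }z\in\R^2 .
\end{equation}
In particular, this is an open condition on $F$. The same holds for $b>\max\rho_1(F)$.

An open disk $B\subseteq\R^2$ {\em returns with speed} $x(v)/n$ if $F^n(B)\cap(B+v)\ne\emptyset$, where $n\geq1$ and $v\in\Z^2$. We call $F$ {\em $(\delta,b)$-returning} if every open disk of radius $\delta$ returns with some speed less than $b$. By compactness of $\T^2$, this is an open condition on the pair $(F,b)$.

\begin{lem}\label{l.returns}
If $f$ preserves area and $\rho_1(F)=\{\alpha\}$ with $\alpha\notin\Q$, then $F$ is $(\delta,\alpha)$-returning for every $\delta>0$.
\end{lem}
\begin{proof}
It suffices to consider a disk $B$ that projects injectively to $\T^2$. For almost every $z\in B$, let $n(z)$ be the first return time and write $F^{n(z)}(z)=P(z)+v(z)$ with $P(z)\in B$ and $v(z)\in\Z^2$. Let $U\subseteq\T^2$ be the union of the iterates of the projection of $B$. Since $P$ preserves area, Kac's decomposition of $U$ gives
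\[
\int_B\big(x(v(z))-\alpha n(z)\big)\,dz=\int_U(x\circ F-x-\alpha)\,dz=0 .
\]
The first integrand never vanishes, so it is negative somewhere.
\end{proof}

We will use the following known result. It combines theorems of Franks and, for $k\ne0$, of Doeff and of Addas-Zanata, Tal and Garcia; see \cite[Section 5]{LC3} and \cite{ATG}. Here $\rho(F)\subseteq\R^2$ is the rotation set of \cite{MZ}.

\begin{thm}\label{t.known}
Let $f$ be area-preserving, of type $k$ and without periodic points. If $k\neq0$, then $\rho_1(F)$ is a single irrational number. If $k=0$, then $\rho(F)$ is a point or a segment, and is disjoint from $\Q^2$.
\end{thm}

\subsection{Two approximation lemmas.}

The first lemma is due to Oh and Sikorav. We include a proof because we will need it to respect a symmetry.

\begin{lem}\label{l.smooth}
Every area-preserving homeomorphism $f$ of $\T^2$ is a uniform limit of area-preserving $C^\infty$-diffeomorphisms.
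\end{lem}
\begin{proof}
Choose diffeomorphisms $f_n\to f$, and let $\mu_n$ be the image of area under $f_n$. By \cite{CE}, for each smooth positive probability density on $\T^2$ there is a convex function $\theta$, unique up to a constant, such that $\theta-|z|^2/2$ is periodic and $\nabla\theta$ sends area to the given density. Moreover, $\nabla\theta$ is a smooth diffeomorphism. Let $\theta_n$ correspond to $\mu_n$, with $\theta_n(0)=0$.

The functions $\theta_n-|z|^2/2$ are uniformly Lipschitz, and $\mu_n$ tends weakly to area. By uniqueness, the only possible limit of $(\theta_n)$ is $|z|^2/2$. Convexity then implies $\nabla\theta_n\to\mathrm{Id}$ uniformly. The maps $(\nabla\theta_n)^{-1}\circ f_n$ are as required.
\end{proof}

A {\em skew rotation} is a map $(x,y)\mapsto(a(x),y+\psi(x))$, where $a$ lifts an orientation-preserving circle homeomorphism and $\psi$ is continuous with $\psi(x+1)=\psi(x)+k$. Its {\em base number} is the rotation number of $a$.

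\begin{lem}\label{l.skew}
A skew rotation with irrational base number $\alpha$ is a uniform limit of maps $HA_{\alpha,\beta}H^{-1}$ with $H\in\cH$ and $\beta\in\R$. If $\psi=0$, one can take $\beta=0$ and $H(x,y)=(h(x),y)$.
\end{lem}
\begin{proof}
Let $p:\R\to\R$ be the lifted Poincar\'e semiconjugacy of $a$. The group generated by $a$ and the unit translation permutes the fibres of $p$ freely. Hence there is a function $\vartheta:\R\to\R$, not necessarily continuous, which is invariant under this group and strictly increasing on each fibre.

Let $E\subseteq\R$ be the lift of a finite subset of the circle. For small $\eps>0$, the function $p+\eps\vartheta$ is strictly increasing on $E\cup a(E)$. Extend it from this set to a lift $h^{-1}$ of a circle homeomorphism. Then $a'=hR_\alpha h^{-1}$ agrees with $a$ on $E$, so it is close to $a$ if $E$ is sufficiently dense.

The map $(a'(x),y+\psi(x))$ is conjugate, by $(h(x),y)$, to $(x+\alpha,y+\psi(h(x)))$. Now approximate $\psi(h(x))-kx$ by a trigonometric polynomial. The latter has the form $\beta+\theta(x+\alpha)-\theta(x)$ with $\theta$ periodic, so the resulting map is conjugate to $A_{\alpha,\beta}$ by $(x,y+\theta(x))$.
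\end{proof}

Since diffeomorphisms are dense in $\cH$, the conjugacies in approximations of this kind can always be taken smooth.

\subsection{Holomorphic cylinders.}\label{Cylinders}

In this subsection, $F$ lifts an arbitrary $C^\infty$-diffeomorphism of type $k$. Write $F=A_{0,0}\circ F_0$ with $F_0\in\cH$. Join the identity to $F_0$ by a smooth isotopy in $\cH$, and then $F_0$ to $F$ by composing with the shears $(x,y+\theta kx)$, $0\le\theta\le1$. By periodicity, there is $K\ge1$ such that
\begin{equation}\label{e.K}
\|M\|^2\le K\det M
\end{equation}
whenever $M^{-1}$ is the derivative, at some point, of a map in this path.

Given $\tau\in(0,1/4)$, we run through the path smoothly during the time interval $[\frac12-\tau,\frac12+\tau]$ and extend by $\phi_{t+1}=\phi_t\circ F$. This gives an isotopy $(\phi_t)_{t\in\R}$ with $\phi_t=F^n$ for $|t-n|\le\frac12-\tau$. Note that $K$ does not depend on $\tau$. The generating vector field is $1$-periodic in $t$ and has the form
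\[
X_t(z)=k\chi'(t)\,x(z)\,e_2+Y_t(z).
\]
Here $Y_t$ is $\Z^2$-periodic, $\chi(t)=n$ for $|t-n|\leq\frac12-\tau$, and $\chi(t)\in\Z$ whenever $Y_t\not\equiv0$.

Write $\zeta=s+it$ and fix $L>0$. We consider smooth solutions $u:\C\to\R^2$ of
\begin{equation}\label{e.CR}
\partial_tu=X_t(u)+i\,\partial_su,\qquad u(\zeta+L)=u(\zeta)+e_2 .
\end{equation}
The first equation says $2\bar\partial u=iX_t(u)$. In particular, $u$ is holomorphic on the strips $|t-n|<\frac12-\tau$. Let $\Sigma_L$ be the set of solutions for which
\[
\osc(u):=\sup_{t\in\R}\ \operatorname{diam}u([0,L]+it)<\infty .
\]
If $u\in\Sigma_L$, $\sigma\in\R$, $n\in\Z$ and $v\in\Z^2$, then
\[
u^\sigma:=u(\cdot+\sigma),\qquad u(\cdot+in),\qquad T_vu:=u+v+k\,x(v)\chi(t)e_2
\]
also belong to $\Sigma_L$. Since $u$ is unbounded on $\R$, we have $u^\sigma\ne u$ for $\sigma\ne0$.

We need two standard facts; see \cite[Section 2.3 and Appendix B]{MS}.
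\begin{itemize}
\item[(A)] {\em Elliptic regularity.} Continuous weak solutions of $2\bar\partial u=iX_t(u)$ are smooth, and a locally bounded sequence of solutions has a subsequence converging in $C^\infty_{\rm loc}$.
\item[(B)] {\em Similarity principle.} If a smooth function $w\not\equiv0$ on $\C$ satisfies $|\bar\partial w|\le C|w|$, then its zeros are isolated and have positive index.
\end{itemize}
As $X_t$ is uniformly Lipschitz, (B) applies to the difference of two distinct solutions, and to $\partial_su$. Further, the mean $m(t)=\frac1L\int_0^Lu\,ds$ satisfies
\begin{equation}\label{e.mean}
m'(t)=\frac1L\int_0^LX_t(u)\,ds+\frac{ie_2}L .
\end{equation}
By Gronwall's inequality, bounds on $u(0)$ and $\osc(u)$ therefore give local bounds on $u$, so that (A) applies.

\begin{lem}\label{l.exist}
For every $z\in\R^2$ there is $u\in\Sigma_L$ with $u(0)=z$ and $\osc(u)\le C$. The constant is independent of $z$ and locally uniform in $L$.
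\end{lem}
\begin{proof}
We first replace the factor $x(z)$ in $X_t$ by $S(x(z))$, where $S$ is smooth and bounded with $|S'|\le1$. Then $X$ is bounded, and we can use a fixed point argument as in \cite{Ch}.

On the cylinder $Z=\C/L\Z$, the function $\kappa(\zeta)=L^{-1}\cot(\pi\zeta/L)$ is a fundamental solution of $\bar\partial$, and it converges exponentially to a constant at each end. Hence $\lambda(a)=\|\kappa(\cdot+a)-\kappa\|_{L^1(Z)}$ is finite and continuous in $a$. For a bounded function $g$ on $Z$, put
\[
\mathcal Tg(\zeta)=\int_Z\big(\kappa(\zeta-\zeta')-\kappa(-\zeta')\big)\,g(\zeta')\,ds'dt' .
\]
Then $\bar\partial\mathcal Tg=g$, $\mathcal Tg(0)=0$ and $|\mathcal Tg(\zeta+a)-\mathcal Tg(\zeta)|\le\|g\|_\infty\lambda(a)$. For large $C_0$, the operator
\[
v\ \longmapsto\ z+\tfrac12\mathcal T\big(iX_t(v+se_2/L)-e_2/L\big)
\]
thus preserves the set of functions $v:Z\to\C$ with $v(0)=z$ and $|v(\zeta+a)-v(\zeta)|\le C_0\lambda(a)$. This set is convex and compact for locally uniform convergence, and the operator is continuous by dominated convergence. The Schauder--Tychonoff theorem gives a fixed point $v$. Then $u=v+se_2/L$ solves \eqref{e.CR} for the modified field. It is uniformly continuous, so its gradient is bounded by interior elliptic estimates.

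Next, we bound $\osc(u)$ independently of $S$ and $z$. Write $x,y$ for the components of $u$, let $\bar x=x(m)$, and put
\[
E(t)=\int_0^L|\partial_su|^2\,ds,\qquad Q(t)=\int_0^L(x-\bar x)\,\partial_sy\,ds .
\]
Poincar\'e's inequality gives $|Q|\le CE$. Integration by parts gives
\[
Q'+\bar x'=\int_0^L\det(\partial_tu,\partial_su)\,ds=\int_0^L\det(Y_t(u),\partial_su)\,ds-E ,
\]
because $\int_0^LS(x)\partial_sx\,ds=0$. Moreover, $\bar x'$ is bounded by \eqref{e.mean}. Therefore
\[
Q'\le C-E/2\le C-c|Q|
\]
with $c>0$. If $|Q|>C/c$ at some time, then $Q$ is unbounded in the future or in the past, contrary to the gradient bound. So $|Q|\le C/c$, and consequently $\int_t^{t+1}E$ is uniformly bounded.

Let $v_0$ be $v$ minus its mean in $s$. We have just shown that $v_0$ is uniformly bounded in $L^2$ on strips of height one. Moreover,
\[
|\bar\partial v_0|\le C\Big(1+|v_0|+\frac1L\int_0^L|v_0|\,ds\Big).
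\]
On such strips, the interior $L^p$-estimates for $\bar\partial$ now bound $v_0$ successively in $W^{1,2}$, $L^4$, $W^{1,4}$ and $L^\infty$. This bounds $\osc(u)$, with constants that are locally uniform in $L$.

Finally, let $S$ coincide with the identity on larger and larger intervals, and pass to a limit using \eqref{e.mean} and (A).
\end{proof}

The next lemma is the key to the construction.

\begin{lem}\label{l.unique}
If $u_1,u_2\in\Sigma_L$ agree at one point, then $u_1=u_2$.
\end{lem}
\begin{proof}
For distinct $u_1,u_2\in\Sigma_L$, let $W(u_1,u_2;t)$ be the winding number about $0$ of the loop $s\mapsto(u_1-u_2)(s+it)$, $0\le s\le L$. By (B), it is defined for $t$ outside a discrete set and is nonincreasing in $t$. It drops exactly at the heights of the zeros of $u_1-u_2$.

Suppose that there is such a zero. Then $W(u_1,u_2;t_0)\ne0$ for some $t_0$. We assume that this number is negative; otherwise one argues in the same way with $t\to-\infty$. For all $\sigma$ in an open interval $I\ni0$, continuity and monotonicity give
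\begin{equation}\label{e.neg}
W(u_1,u_2^\sigma;t)<0\quad\text{for }t\ge t_0 .
\end{equation}
A loop of bounded diameter that winds around $0$ is bounded, so $u_1-u_2$ is bounded for $t\ge t_0$. We can thus choose integers $n_j\to\infty$ and vectors $v_j\in\Z^2$ such that $T_{v_j}(u_l(\cdot+in_j))$ converges to some $\hat u_l\in\Sigma_L$, for both $l=1,2$.

There is at most one $\sigma$ with $\hat u_1=\hat u_2^\sigma$. For any other $\sigma\in\R$, and for $t$ outside a discrete set,
\[
W(\hat u_1,\hat u_2^\sigma;t)=\lim_{j\to\infty}W(u_1,u_2^\sigma;t+n_j).
\]
By monotonicity, the right side does not depend on $t$. Hence $\hat u_1-\hat u_2^\sigma$ has no zeros. The function $\sigma\mapsto W(\hat u_1,\hat u_2^\sigma;0)$ is therefore defined and locally constant on $\R$ minus at most one point. It vanishes for large $|\sigma|$, since $\hat u_2^{\sigma+L}=\hat u_2^\sigma+e_2$. So it vanishes identically, whereas \eqref{e.neg} shows that it is negative on $I$.
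\end{proof}

Let $u_z$ be the unique element of $\Sigma_L$ with $u_z(0)=z$. By the two lemmas and (A), it depends continuously on $(z,L)$ in $C^\infty_{\rm loc}$. We define
\[
G_L(z)=u_z(i).
\]
This is a homeomorphism of type $k$, with iterates $G_L^n(z)=u_z(in)$ for $n\in\Z$.

For $u\in\Sigma_L$, let $\gamma_t(u)=u(\R+it)$. The derivative $\partial_su$ has no zeros. Indeed, by (B) a zero would persist as a zero of $(u^\sigma-u)/\sigma$ for small $\sigma$, contradicting Lemma~\ref{l.unique}. The same lemma shows that $s\mapsto u(s+it)$ is injective. Thus $\gamma_t(u)$ lifts a smooth essential simple closed curve in $\R^2/\Z e_2$, and it has a left and a right side. Lemma~\ref{l.unique} also gives
\begin{equation}\label{e.disjoint}
\gamma_t(u_1)\cap\gamma_t(u_2)\ne\emptyset\ \text{ for some }t\quad\Longrightarrow\quad u_2=u_1^\sigma\ \text{ for some }\sigma .
\end{equation}

\begin{prop}\label{p.skew}
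There is $H\in\cH$ such that $HG_LH^{-1}$ is a skew rotation. Its base number $r(L)$ depends continuously on $L$.
\end{prop}
\begin{proof}
Define $H=(H_1,H_2)$ by
\begin{equation}\label{e.H}
H_1(z)=\int_{-L/2}^{L/2}x(u_z(s))\,y(\partial_su_z(s))\,ds,\qquad
H_2(z)=\frac1L\int_{-L/2}^{L/2}y(u_z(s))\,ds .
\end{equation}
This map is continuous, commutes with $\Z^2$ and satisfies
\begin{equation}\label{e.flow}
H(u_z(\sigma))=H(z)+(\sigma/L)e_2 .
\end{equation}
If $\gamma_0(u_z)$ and $\gamma_0(u_{z'})$ are disjoint, then $H_1(z')-H_1(z)$ is the signed area between their projections to $\R^2/\Z e_2$, and is nonzero. Together with \eqref{e.disjoint} and \eqref{e.flow}, this shows that $H$ is injective. Hence $H\in\cH$.

Since $G_L$ commutes with the maps $z\mapsto u_z(\sigma)$, the map $HG_LH^{-1}$ commutes with all vertical translations. So it is a skew rotation. Finally, $\rho_1(G_L)=\{r(L)\}$ and $G_L$ depends continuously on $L$. The continuity of $r$ follows from the remark after \eqref{e.N}.
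\end{proof}

\begin{lem}\label{l.sweep}
Let $u\in\Sigma_L$.
\begin{itemize}
\item[(a)] The map $w(s+it)=\phi_t^{-1}(u(s+it))$ is injective on $\C$.
\item[(b)] If a disk $B\subseteq u(\{|t|<\frac12-\tau\})$ returns under $F$ with speed $b$, then $r(L)\le b$.
\end{itemize}
\end{lem}
\begin{proof}
At a point of the moving curve $\gamma_t(u)$, the velocity of a trajectory of $X$ relative to the curve is $X_t(u)-\partial_tu=-i\partial_su$. This vector is nonzero and points to the right. So every trajectory $t\mapsto\phi_t(z)$ meets the moving curve at most once, and crosses it from left to right. This proves (a).

For (b), let $t_*=\frac12-\tau$. Trajectories are stationary for $|t|\le t_*$. Hence $B$ lies to the left of $\gamma_{-t_*}(u)$ and to the right of $\gamma_{t_*}(u)$. Suppose that $z\in B$ and $F^n(z)\in B+v$, where $n\geq 1$ and $b=x(v)/n$. As $n-t_*>t_*$, the point $F^n(z)=\phi_{n-t_*}(z)$ lies to the right of $\gamma_{n-t_*}(u)$. It also lies to the left of $\gamma_{-t_*}(u)+v$.

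By \eqref{e.disjoint}, the curve $\gamma_t(u(\cdot+in))$ is thus strictly to the left of $\gamma_t(T_vu)$ for $t=-t_*$, and hence for all $t$. At $t=0$ we obtain
\[
H_1\big(G_L^n(u(0))\big)<H_1(u(0))+x(v),
\]
which implies $r(L)\le x(v)/n$.
\end{proof}

\begin{lem}\label{l.values}
Suppose that $f$ preserves a smooth area form $\Omega$. Then for every $b<\min\rho_1(F)$ there is $L>0$ with $r(L)=b$.
\end{lem}
\begin{proof}
In this proof, constants do not depend on $L$. Let $u\in\Sigma_L$. Since $x(ie_2)=-|e_2|^2$, equation \eqref{e.mean} gives
\begin{equation}\label{e.r}
\big|\,r(L)+|e_2|^2/L\,\big|\le C .
\end{equation}
In particular, $r(L)\to-\infty$ as $L\to0$. By continuity, it suffices to show that $r(L)>b$ for large $L$.

Normalize $\Omega$ to have total mass one, and lift it to $\R^2/\Z e_2$. Let $\mathcal A(\gamma)$ be the signed $\Omega$-area between $\{x=0\}$ and an essential curve $\gamma$. As $\Omega$ is invariant, $c_0=\mathcal A(F(\gamma))-\mathcal A(\gamma)$ does not depend on $\gamma$. With $w$ as in Lemma~\ref{l.sweep} and $M=D\phi_t^{-1}(u)$, we have
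\begin{equation}\label{e.Dw}
\partial_sw=M\partial_su,\qquad\partial_tw=M(i\partial_su),\qquad\det Dw=\det M\cdot|\partial_su|^2 .
\end{equation}
By Stokes' theorem, there is therefore $c>0$ such that
\[
c\int_0^1\!\!\int_0^L|\partial_su|^2\,ds\,dt\ \le\ \int_{[0,L]\times[0,1]}w^*\Omega\ =\ \mathcal A(\gamma_0(u))-\mathcal A(\gamma_1(u))+c_0 .
\]
Apply this to $u(\cdot+ij)$ and sum over $0\le j<n$. Since $\mathcal A(\gamma_n(u))/n\to r(L)$, we obtain from \eqref{e.r} that
\begin{equation}\label{e.energy}
\limsup_{n\to\infty}\frac1n\int_0^n\!\!\int_0^L|\partial_su|^2\,ds\,dt\le C\quad\text{for }L\ge1 .
\end{equation}

Choose $b'\in(b,\min\rho_1(F))$, and choose $N$ such that \eqref{e.N} holds for $b'$. For all $s\in\R$ and $j\in\Z$, Gronwall's inequality applied to \eqref{e.CR} yields
\[
x\big(u(s+i(j+N))\big)-x\big(u(s+ij)\big)\ \ge\ Nb'-C\int_j^{j+N}|\partial_su|\,dt .
\]
Average over $s\in[0,L]$ and over $j=0,N,2N,\dots$. By \eqref{e.energy} and the Cauchy--Schwarz inequality, this gives $r(L)\ge b'-C/\sqrt L$.
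\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{Proof}

We first show that the skew products of Section~\ref{Cylinders} are good approximations as soon as all small disks return with speeds below the base number.

\begin{prop}\label{p.main}
Let $F$ lift a homeomorphism of type $k$, and let $\eps>0$. There is $\delta>0$, depending only on $\eps$ and the modulus of continuity of $F$, with the following property.

Suppose that $F_1$ lifts a $C^\infty$-diffeomorphism preserving a smooth area form, that $\sup|F_1-F|\le\delta$, and that $F_1$ is $(\delta,b)$-returning for some $b<\min\rho_1(F_1)$. Then there is a map $G$ with $\sup|G-F|<\eps$ which is conjugate, by an element of $\cH$, to a skew rotation with base number $b$.
\end{prop}
\begin{proof}
Let $\omega$ be the modulus of continuity of $F$. Choose $\eta\in(0,1)$ with $3\eta+\omega(3\eta)<\eps$, and put
\[
d=\eta^2/200,\qquad\delta=\eta d/6 .
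\]
Apply Section~\ref{Cylinders} to $F_1$, with $\tau=d/(2K)$ and $K$ as in \eqref{e.K}. By Lemma~\ref{l.values}, there is $L$ with $r(L)=b$. Let $G=G_L$. In view of Proposition~\ref{p.skew}, it remains to estimate $|G(z)-F(z)|$ for given $z$. Write $u=u_z$, so that $G(z)=u(i)$, and let $w$ be as in Lemma~\ref{l.sweep}.

On the strip $|t|<\frac12-\tau$, the map $u=w$ is holomorphic and injective. By Lemma~\ref{l.sweep}(b), the image of this strip contains no disk of radius $\delta$. Koebe's one-quarter theorem thus gives $|u'|\le4\delta/d$ for $|t|\le\frac12-2d$. The same applies to $u(\cdot+i)$. Consequently, for all $s\in[0,1]$,
\begin{equation}\label{e.koebe}
\big|u\big(s+i(\tfrac12-2d)\big)-z\big|\le\eta,\qquad
\big|u\big(s+i(\tfrac12+2d)\big)-G(z)\big|\le\eta .
\end{equation}

To cross the remaining strip, we use the following length--area estimate. Let $J$ be an interval with endpoints $t_0,t_1$, in either order. Let $\Psi:[0,1]\times J\to\R^2$ be smooth and injective, with $|\partial_t\Psi|^2\le K'\det D\Psi$. Given $p\in\R^2$, call $s\in[0,1]$ {\em bad} if
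\[
|\Psi(s,t_0)-p|\le2\quad\text{and}\quad|\Psi(s,t_1)-\Psi(s,t_0)|>\eta .
\]
For bad $s$, the path $\Psi(s,\cdot)$ has a piece of length at least $\eta$ in the disk $\Delta$ of radius $3$ about $p$. Hence
\[
\eta^2\le|J|\,K'\int_J\mathbf 1_\Delta(\Psi)\det D\Psi\,dt .
\]
Integrating in $s$ and using injectivity, we find that the bad set has measure at most $9\pi K'|J|/\eta^2$.

We apply this three times:
\[
\begin{array}{lllll}
\Psi=u,\quad& t_0=\frac12-2d,\quad& t_1=\frac12-\tau,\quad& K'=1,\quad& p=z;\\[2pt]
\Psi=w,& t_0=\frac12-\tau,& t_1=\frac12+\tau,& K'=K,& p=z;\\[2pt]
\Psi=u,& t_0=\frac12+2d,& t_1=\frac12+\tau,& K'=1,& p=G(z).
\end{array}
\]
Injectivity follows from Lemma~\ref{l.sweep}(a), and the differential inequality for $w$ from \eqref{e.K} and \eqref{e.Dw}. In each case $K'|J|\le2d$, so each bad set has measure at most $18\pi/200<1/3$.

Choose $s\in[0,1]$ outside all three bad sets, and let $z'=w(s+i(\frac12+\tau))$. By \eqref{e.koebe} and the first two cases, $|z'-z|\le3\eta$. Since $F_1(z')=u(s+i(\frac12+\tau))$, \eqref{e.koebe} and the third case give $|F_1(z')-G(z)|\le2\eta$. Therefore
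\[
|G(z)-F(z)|\le2\eta+\delta+\omega(3\eta)<\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We begin with the second statement, so assume that $\rho_1(F)=\{\alpha\}$ with $\alpha\notin\Q$. We use Proposition~\ref{p.main} twice: first to move the rotation number away from $\alpha$, and then to move it back.

Let $\eps>0$, and let $\delta$ be given by Proposition~\ref{p.main}. By Lemma~\ref{l.returns} and openness, $F$ is $(\delta,b)$-returning for some irrational $b<\alpha$. Every sufficiently close area-preserving smooth approximation $F_1$, as provided by Lemma~\ref{l.smooth}, is again $(\delta,b)$-returning and satisfies $b<\min\rho_1(F_1)$. Proposition~\ref{p.main} and Lemma~\ref{l.skew} therefore show that $F$ is a uniform limit of maps $HA_{b,\beta}H^{-1}$ with $b<\alpha$ and $H\in\cH$ a diffeomorphism.

The map $z\mapsto-F(-z)$ is also of type $k$, and has rotation interval $\{-\alpha\}$. Applying the above to it, we see that
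\begin{equation}\label{e.above}
F\ \text{ is a uniform limit of smooth conjugates }HA_{b,\beta}H^{-1}\text{ with }b>\alpha .
\end{equation}

Now let $F_1$ be one of the maps in \eqref{e.above}, so close to $F$ that $\sup|F_1-F|\le\delta$ and $F_1$ is $(\delta,\alpha)$-returning. It preserves the smooth area form $H_*(dx\wedge dy)$, and $\alpha<\min\rho_1(F_1)$. Proposition~\ref{p.main} thus yields a conjugate of a skew rotation with base number exactly $\alpha$ within distance $\eps$ of $F$. By Lemma~\ref{l.skew}, some smooth conjugate of a map $A_{\alpha,\beta}$ is also within distance $\eps$ of $F$. If $k\ne0$, a horizontal translation conjugates $A_{\alpha,\beta}$ to $A_{\alpha,0}$. This proves the second statement.

By Theorem~\ref{t.known}, and after a linear change of coordinates, the first statement follows as well, unless $k=0$ and $\rho(F)$ is a nondegenerate segment without rational points. In this case no iterate of $f$ is annular, since otherwise the segment would lie on a rational line. As $f$ is nonwandering and has no periodic points, every nonempty invariant open set is then fully essential, and any two such sets meet (see \cite{KT} and \cite[Section 2.2]{JT}). Hence $f$ has a dense orbit.

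Given $\eps>0$, take $\delta$ from Proposition~\ref{p.main}. Choose disks $B_1,\dots,B_l$ such that each disk of radius $\delta$ contains an integer translate of one of them. Choose a small disk $B_0$ around a lift of a point with dense orbit, such that for each $j$ some iterate of $B_0$ lies in an integer translate of $B_j$. By recurrence, $F^n(B_0)$ meets $B_0+v$ for some $n\ge1$ and $v\in\Z^2$. Since $F$ commutes with $\Z^2$, it follows that $F^n(B)$ meets $B+v$ for {\em every} disk $B$ of radius $\delta$.

The rational point $v/n$ does not belong to the compact convex set $\rho(F)$, so a primitive integer linear form separates the two. After a change of coordinates in $\mathrm{SL}(2,\Z)$, we thus have
\[
x(v)/n<b<\min\rho_1(F)
\]
for some irrational $b$. We keep the original norm, so $\delta$ is unaffected and $F$ is $(\delta,b)$-returning. Lemma~\ref{l.smooth}, Proposition~\ref{p.main} and Lemma~\ref{l.skew} now give a smooth conjugate of a rotation within distance $\eps$ of $F$.
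\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.minimal}]
An invariant probability measure of a minimal homeomorphism has full support and no atoms. By the Oxtoby--Ulam theorem \cite{OU}, it is the image of area under a homeomorphism, so Theorem~\ref{t.main} applies to a conjugate of the map. Once the conjugacy is fixed, it can be smoothed, and the affine map can be perturbed to a minimal one.

Minimality and the three listed properties are all $G_\delta$ conditions, so it remains to check that each of the latter holds on a dense set of minimal maps. Conjugates of minimal rotations are uniquely ergodic and uniformly rigid. By \cite{KK}, every smooth conjugate of a rotation is a limit of minimal, topologically weakly mixing diffeomorphisms.
\end{proof}

\section{Pseudo-rotations of the annulus}\label{Annulus}

We deduce Theorem~\ref{t.annulus} by doubling the annulus. The uniqueness in Lemma~\ref{l.unique} forces the construction to respect the resulting symmetry.

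\begin{proof}[Proof of Theorem~\ref{t.annulus}]
Identify the annulus with $\T^1\times[0,\frac12]$. We use the standard norm, so that $e_2=i$ and $\iota(x,y)=(x,-y)$ is complex conjugation. Call an element of $\cH$ {\em symmetric} if it commutes with $\iota$. A symmetric map preserves the lines $y=0$ and $y=\frac12$, and so induces a homeomorphism of the annulus isotopic to the identity. Conversely, a lift of $f$ extends by reflection to a symmetric area-preserving map $F$ with $\rho_1(F)=\{\alpha\}$. We check that the proof of the second statement of Theorem~\ref{t.main} can be carried out with symmetric maps.

A homeomorphism of the annulus isotopic to the identity can be approximated by diffeomorphisms that have the form $(a(x),y)$ near each boundary circle, and these are smoothly isotopic to the identity through maps of the same form. Hence every symmetric map is a limit of symmetric diffeomorphisms that are symmetrically isotopic to the identity. For such approximations, the maps $\nabla\theta_n$ in Lemma~\ref{l.smooth} are symmetric by uniqueness, and linear interpolation joins them symmetrically to the identity. So the area-preserving approximations of $F$ may be taken of the same kind. Conjugates of horizontal translations by symmetric diffeomorphisms are of this kind as well.

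If we use a symmetric isotopy in Section~\ref{Cylinders}, then $\Sigma_L$ is invariant under
\[
u\longmapsto\big(s+it\mapsto\iota(u(-s+it))\big).
\]
By Lemma~\ref{l.unique}, it follows that $u_{\iota(z)}(s+it)=\iota(u_z(-s+it))$. Thus both $G_L$ and the map $H$ in \eqref{e.H} are symmetric. The skew rotation $HG_LH^{-1}(x,y)=(a(x),y+\psi(x))$ then commutes with $\iota$, which forces $\psi=0$. Lemma~\ref{l.skew} approximates it by symmetric conjugates of a horizontal translation, and the conjugacies can be smoothed symmetrically.

Both applications of Proposition~\ref{p.main} therefore produce symmetric approximations. We conclude that $F$ is a uniform limit of maps $H_nA_{\alpha,0}H_n^{-1}$, where the $H_n$ are symmetric diffeomorphisms. Restricting to the annulus completes the proof.
\end{proof}

\end{document}
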